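\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newtheorem{alemma}{Lemma}
\renewcommand{\thealemma}{A\arabic{alemma}}

\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\T}{\mathcal T}
\newcommand{\Pn}{\mathbb P}
\newcommand{\eff}{\varphi_{\mathrm{eff}}}
\newcommand{\sm}{\setminus}

\title{\bf Composed Doubly Robust Operators for Nested Markov Models, with Application to Efficient Estimation of Identifiable Causal Effects}
\author{Claude}
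\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Causal graphs with hidden variables restrict the observed data through Verma constraints, which are independences that appear only after reweighting. Efficiency theory under these constraints is available for finite state spaces and for a single constraint. For general graphs with continuous variables, it has been open how to estimate an identifiable effect efficiently. We solve this problem for densities bounded away from zero and infinity. We attach a doubly robust operator to each reweighting step, compose the operators, and prove that the compositions generate exactly the orthocomplement of the tangent space, with a uniform spectral gap. Every identifiable effect then has an estimator that is both efficient and multiply robust: its bias involves only products of nuisance errors. For densities of H\"older smoothness $\alpha$, a higher order version attains the efficiency bound uniformly whenever $\alpha>d^*/4$, where $d^*$ is the largest dimension of a district together with its parents. A lower bound for the napkin graph shows that the constant $1/4$ cannot be improved.
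\end{abstract}

\section{Introduction}

In most observational studies, some common causes of the recorded variables go unmeasured. Such a study can be described by an acyclic directed mixed graph (ADMG), whose directed edges stand for direct effects and whose bidirected edges stand for hidden common causes. Complete algorithms decide which effects are identifiable from the graph \citep{tian,huang,shpitser}. The graph also restricts the observed law. For example, suppose that a first treatment is randomized and affects the outcome only through a second treatment. The first treatment is then independent of the outcome, given the second, once the data are inversely weighted by the propensity of the second. Restrictions of this type are called Verma constraints \citep{robins86,verma}. Together with the ordinary conditional independences, they define the nested Markov model \citep{richardson}.

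These constraints carry information. In a graph with four variables, \citet{napkin} report variance reductions approaching a factor of three. How to use all the constraints of a general graph is an open problem, raised by \citet{bhattacharya} and again by \citet{guo}.

The problem has three layers. First, different constraints hold under different reweighted laws and overlap with one another. The tangent space of an intersection of models can be smaller than the intersection of their tangent spaces, so the constraints cannot simply be treated one at a time. Second, with continuous variables the projection that defines the efficient influence function is infinite dimensional and could be ill-posed. Third, the weights must be estimated, and their errors must not spoil the gain.

Our starting point is an idea of \citet{wang}. To handle left truncation and right censoring, they give each source of bias its own augmented inverse probability weighting operator and compose the two. Any estimating function for the unbiased data is thereby carried to the observed data, and its robustness is preserved. Their estimating function need not be efficient, because their model is not saturated. We use compositions of this kind in two ways. Applied to the estimand, they give a multiply robust estimating function. Applied to the independences that hold after reweighting, they give mean zero corrections. We prove that these corrections account for all the information in the model, and that the best one can be computed stably and estimated. The results hold for every ADMG.

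\subsection{Related work}

For graphs without hidden variables, efficient estimation is studied by \citet{smucler}. \citet{bhattacharya} extend the theory to ADMGs whose model coincides with that of a directed acyclic graph, and give weighting estimators in general. For discrete variables, \citet{jung} construct debiased estimators of all identifiable effects, without aiming at the bound of the constrained model. \citet{liu} exploit a particular Verma constraint in longitudinal studies.

Four recent papers are the closest to ours. \citet{napkin} treat the napkin graph; their estimators are efficient when the trapdoor variable is discrete and locally efficient when it is continuous. \citet{nabi} characterize the orthocomplement of the tangent space for models defined by a single Verma constraint. \citet{phung} characterize it for Markov models defined by ordinary conditional independences. \citet{wei} develops the tangent geometry and efficient estimators for arbitrary ADMGs on finite state spaces. We allow any number of constraints and arbitrary state spaces at the same time, and we give explicit conditions under which the bound is attained.

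Several tools are borrowed. Sequential augmentation and its multiple robustness are due to \citet{bang}, \citet{luedtke17} and \citet{rotnitzky17}. \citet{luedtke24} obtains influence functions by composing adjoints. The recursion in Lemma~\ref{lem:par} is a version for densities of the M\"obius parameterization of \citet{evans19}. Our higher order correction follows \citet{robins08} and \citet{koltchinskii}, and the lower bound uses the mixture method of \citet{birge} and \citet{robins09}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} defines the model and the estimands. Section~\ref{sec:op} introduces the operators and finds all influence functions. Section~\ref{sec:est} gives the estimators and their theory. Section~\ref{sec:app} applies the results to the napkin graph and gives the lower bound, and Section~\ref{sec:disc} discusses limitations. Proofs are in the Appendix.

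\section{Preliminaries}\label{sec:prelim}

\subsection{Estimands and assumptions}

Let $G$ be an ADMG on a finite vertex set $V$, with a topological order $\prec$. For $R\subseteq V$, let $\bar R$ consist of $R$ and the parents of its vertices. Let $H(R)$ be the set of vertices of $R$ with no child in $R$. Let $\D(R)$ be the set of \emph{districts} of $R$, that is, its connected components under the bidirected edges within $R$. We write $R_{\succ v}=\{u\in R:u\succ v\}$, and similarly for $\succeq,\prec,\preceq$.

We observe $n$ independent copies of $X=(X_v)_{v\in V}$, with empirical measure $\Pn_n$. Each $X_v$ takes values in an arbitrary measurable space with a reference probability measure $\mu_v$. Let $\mu$ be their product and $\|\cdot\|_r$ the norm of $L^r=L^r(\mu)$. Let $I_R$ denote integration over $x_R$ with respect to $\prod_{v\in R}\mu_v$, and $E_q$ expectation under a density $q$. Let $\Pc_K$ be the set of $\mu$-densities with values in $[1/K,K]$, and let $\Pc=\bigcup_K\Pc_K$.

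\begin{assumption}[Strict positivity]\label{as:pos}
The density $p$ of $X$ belongs to $\Pc_K$ for a known $K$.
\end{assumption}

A \emph{kernel on $R$} is a density $r\in\Pc$ with $I_Rr=1$. For $v\in R$ and $D\subseteq R$, define
\begin{equation}\label{eq:tian}
r_{(v)}=\frac{I_{R_{\succ v}}r}{I_{R_{\succeq v}}r},\qquad r^D=\prod_{v\in D}r_{(v)} .
\end{equation}
The factor $r_{(v)}$ does not involve $x_{R_{\succ v}}$ and satisfies $I_vr_{(v)}=1$. Hence $r^D$ is a kernel on $D$, and $r^R=r$.

A \emph{route} from $R$ is a sequence $\gamma=(C_1,h_1,C_2,\dots,h_{k-1},C_k)$, $k\ge1$, such that $C_1\in\D(R)$, $h_i\in H(C_i)$ and $C_{i+1}\in\D(C_i\sm h_i)$. Its endpoint is $C_\gamma=C_k$. Given a kernel $r$ on $R$, put
\[
r_1=r^{C_1},\qquad r_{i+1}=(I_{h_i}r_i)^{C_{i+1}},\qquad r_\gamma=r_k,
\]
where $I_{h_i}r_i$ is regarded as a kernel on $C_i\sm h_i$. Let $\Gamma$ be the finite set of routes from $V$. Their endpoints are the \emph{intrinsic sets}.

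\begin{assumption}[Nested Markov property]\label{as:nest}
The density $p$ belongs to
\[
\N=\{p\in\Pc: p_\gamma\text{ is a function of }x_{\bar C_\gamma}\text{ only, for every }\gamma\in\Gamma\}.
\]
\end{assumption}

This is the recursive definition of the nested Markov model \citep{evans18,evans19}, with the recursion written out. It holds for margins of hidden variable models with latent projection $G$ \citep{richardson}. For $p\in\N$, the kernel $p_\gamma$ depends on $\gamma$ only through $C=C_\gamma$ (see Lemma~\ref{lem:fam}), and we denote it by $q_C$.

Let $S\neq\varnothing$ be a set whose districts are all intrinsic, and let $\omega$ be a known bounded function. Our estimand is
\begin{equation}\label{eq:psi}
\psi(p)=\int\omega\,q_S\,d\mu,\qquad q_S=\prod_{D\in\D(S)}q_D .
\end{equation}
To see what this covers, take disjoint sets $A$ of treatments and $Y$ of outcomes. Let $S$ be the set of ancestors of $Y$, including $Y$, in the subgraph on $V\sm A$. The law of $X_Y$ under the intervention $X_A=a$ is identifiable exactly when all districts of $S$ are intrinsic, and its density is then $I_{S\sm Y}q_S$ at $x_A=a$ \citep{richardson}. Thus $\omega=\nu(x_Y)g(x_A)$, with $\nu$ and $g$ bounded, gives every identifiable counterfactual mean or contrast for discrete treatments. It also gives means under interventions that draw a continuous treatment from a bounded density $g$.

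A \emph{path} through $p$ with score $s$ is a family $p_t$ that stays in one set $\Pc_{K'}$ and satisfies $(p_t-p)/t\to ps$ in $L^2$ as $t\to0$. Such paths are differentiable in quadratic mean. The tangent space $\T\subseteq L^2_0(p)$ is the closed linear span of the scores of paths in $\N$, and $\T^\perp$ is its orthocomplement in $L_0^2(p)$. An \emph{influence function} is a $\varphi\in L^2_0(p)$ with $d\psi(p_t)/dt|_{t=0}=E_p(\varphi s)$ for all paths in $\N$. The efficient one, $\eff$, is the one in $\T$.

\subsection{Fixings and their scores}

For $q\in\Pc$, $v\in V$ and $B\subseteq V\sm v$, let $\pi_0=I_{V\sm(B\cup v)}q/I_{V\sm B}q$ be the conditional density of $X_v$ given $X_B$. The \emph{fixing} $(v,B)$ replaces $q$ by the density $q/\pi_0\in\Pc$.

Every route is a sequence of fixings. The passage from $r$ to $I_hr$ is the fixing $(h,V\sm h)$. The passage from $r$ to $r^D$ divides out the factors $r_{(v)}$, $v\in R\sm D$, one at a time, say in increasing order. Each division is the fixing $(v,V\sm R_{\succeq v})$. Indeed, if $r'$ is a product of factors that includes $r_{(v)}$, then $I_{R_{\succ v}}r'/I_{R_{\succeq v}}r'=r_{(v)}$.

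We therefore attach to $\gamma\in\Gamma$ its fixings $(v_j,B_j)$, $j=1,\dots,J$, with propensities $\pi_{j0}$ and intermediate densities
\[
p^{(0)}=p,\qquad p^{(j)}=p^{(j-1)}/\pi_{j0},\qquad p^{(J)}=p_\gamma .
\]
Define $\A_\gamma=\A_J\circ\dots\circ\A_1$, where
\[
\A_js=s-E_{p^{(j-1)}}(s\mid X_{v_j},X_{B_j})+E_{p^{(j-1)}}(s\mid X_{B_j}).
\]

\begin{lemma}[Scores]\label{lem:score}
If $p_t$ is a path through $p\in\Pc$ with score $s$, then $(p_t)_\gamma$ is a path through $p_\gamma$ with score $\A_\gamma s$.
\end{lemma}

\section{Multiply robust approaches under Verma constraints}\label{sec:op}

\subsection{Doubly robust fixing operators}

Let $\pi_j$ and $m_j$ be working functions of $(x_{v_j},x_{B_j})$, with $\pi_j$ bounded away from zero and infinity and $m_j\in L^2$. To the $j$th fixing we attach the operator
\begin{equation}\label{eq:op}
\V_j(\zeta)=\frac{\zeta-m_j}{\pi_j}+I_{v_j}m_j .
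\end{equation}
As in \citet{wang}, we compose the operators: $\V_\gamma=\V_1\circ\dots\circ\V_J$. Put $\zeta_J=\zeta$ and $\zeta_{j-1}=\V_j(\zeta_j)$, so that $\zeta_0=\V_\gamma(\zeta)$. The target of $m_j$ is
\[
m_j^\dagger=E_{p^{(j-1)}}(\zeta_j\mid X_{v_j},X_{B_j}),
\]
where $\zeta_j$ is formed with the working functions of the later steps. Choosing $\pi_j=\pi_{j0}$ and $m_j=m_j^\dagger$ at all steps gives a bounded linear operator on $L^2$, which we denote by $\V^p_\gamma$.

\begin{lemma}[Multiple robustness of $\V_\gamma$]\label{lem:dr}
For $p\in\Pc$ and $\zeta,s\in L^2$,
\begin{align}
E_p\V_\gamma(\zeta)-E_{p_\gamma}\zeta&=\sum_{j=1}^JE_{p^{(j-1)}}\Big\{\Big(\frac1{\pi_j}-\frac1{\pi_{j0}}\Big)(m_j^\dagger-m_j)\Big\},\label{eq:bias}\\
E_p(s\,\V_\gamma^p\zeta)&=E_{p_\gamma}(\zeta\,\A_\gamma s).\label{eq:adj}
\end{align}
\end{lemma}

So $\V_\gamma$ carries a mean under $p_\gamma$ to the observed data if, at each step, one of the two working functions is correct. At a step with $B_j=V\sm v_j$ we have $m_j^\dagger=\zeta_j$, so $\V_j=I_{v_j}$ and nothing needs to be estimated. We always make this choice.

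\subsection{All influence functions}

Let $Q_\gamma=1-I_{V\sm\bar C_\gamma}$ and $\K_\gamma=Q_\gamma L^2$. Neither depends on $p$. If $p\in\N$ and $\zeta\in\K_\gamma$, then $E_{p_\gamma}\zeta=0$, so $\V_\gamma^p\zeta$ has mean zero in the observed data. The next theorem shows that these functions span all of $\T^\perp$.

\begin{theorem}[Completeness of the operators]\label{thm:tan}
Under Assumptions~\ref{as:pos} and~\ref{as:nest}:
\begin{itemize}
\item[(i)] $\T=\{s\in L^2_0(p):Q_\gamma\A_\gamma s=0\text{ for all }\gamma\in\Gamma\}$.
\item[(ii)] There is $\lambda>0$, the same for all $p\in\N\cap\Pc_K$, such that
\[
\sum_{\gamma\in\Gamma}E_{p_\gamma}(Q_\gamma\A_\gamma s)^2\ge\lambda E_ps^2\qquad\text{for all }s\in\T^\perp .
\]
\item[(iii)] $\T^\perp=\{\sum_{\gamma\in\Gamma}\V_\gamma^p\zeta_\gamma:\zeta_\gamma\in\K_\gamma\}$.
\end{itemize}
\end{theorem}

No closure is taken in (iii). Part (ii) says that projection onto $\T$ is well-posed, which is what makes estimation possible.

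For each $D\in\D(S)$, choose a route $\gamma_D$ with endpoint $D$. For any $p\in\Pc$, define
\[
\Psi(p)=\int\omega\prod_{D\in\D(S)}p_{\gamma_D}\,d\mu,\qquad
\varphi_0=\sum_{D\in\D(S)}\Big\{\V^p_{\gamma_D}\Big(\omega\prod_{D'\ne D}p_{\gamma_{D'}}\Big)-\Psi(p)\Big\}.
\]
On $\N$ we have $\Psi=\psi$. Let $\Lambda\ge\lambda$ be a constant, computable from $K$ and $G$, such that the left side in (ii) is at most $\Lambda E_ps^2$ for all $s$. Starting from $\zeta^{(0)}_\gamma=0$, run the iteration of \citet{landweber}:
\begin{equation}\label{eq:iter}
\zeta_\gamma^{(k+1)}=\zeta_\gamma^{(k)}+\Lambda^{-1}Q_\gamma\A_\gamma\varphi_k,\qquad
\varphi_k=\varphi_0-\sum_{\gamma\in\Gamma}\V_\gamma^p\zeta_\gamma^{(k)} .
\end{equation}

\begin{corollary}[Efficient influence function]\label{cor:eif}
Under Assumptions~\ref{as:pos} and~\ref{as:nest}, the influence functions of $\psi$ are exactly the functions $\varphi_0-\sum_\gamma\V^p_\gamma\zeta_\gamma$ with $\zeta_\gamma\in\K_\gamma$. Moreover,
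\[
E_p(\varphi_k-\eff)^2\le(1-\lambda/\Lambda)^{2k}E_p\varphi_0^2 .
\]
The functions $\zeta_\gamma^{(k)}$ converge in $L^2$ to limits $\zeta^*_\gamma\in\K_\gamma$, and $\eff=\varphi_0-\sum_\gamma\V_\gamma^p\zeta_\gamma^*$.
\end{corollary}

\subsection{A multiply robust estimating function}

Let $\tilde q_D$, $D\in\D(S)$, be bounded working versions of the $q_D$, and let $\zeta_\gamma\in\K_\gamma$. Define
\begin{equation}\label{eq:U}
U=\sum_{D\in\D(S)}\V_{\gamma_D}\Big(\omega\prod_{D'\neq D}\tilde q_{D'}\Big)-(|\D(S)|-1)\int\omega\prod_{D}\tilde q_D\,d\mu-\sum_{\gamma\in\Gamma}\V_\gamma(\zeta_\gamma).
\end{equation}
Each occurrence of an operator has its own working functions $(\pi_j,m_j)$.

\begin{lemma}[Multiple robustness of $U$]\label{lem:U}
Under Assumptions~\ref{as:pos} and~\ref{as:nest},
\begin{equation}\label{eq:Ubias}
|E_pU-\psi|\lesssim\sum\|\pi_j-\pi_{j0}\|_2\,\|m_j-m_j^\dagger\|_2+\sum_{D\ne D'}\|\tilde q_D-q_D\|_2\,\|\tilde q_{D'}-q_{D'}\|_2 .
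\end{equation}
The first sum is over the steps of all operators in \eqref{eq:U}. The constant depends only on $G$, $K$, and bounds for $|\omega|$, $1/\pi_j$ and $|\tilde q_D|$.
\end{lemma}

Hence $E_pU=\psi$ if each step has one correct working function and at most one $\tilde q_D$ is wrong. This holds for every choice of the $\zeta_\gamma$.

\section{Estimation and theory}\label{sec:est}

The functions $\zeta^*_\gamma$ need only be estimated consistently. One way is to run \eqref{eq:iter} with a pilot density $\hat p$ in place of $p$. The pilot need not belong to $\N$, and the resulting $\hat\zeta^{(k)}_\gamma$ belongs to $\K_\gamma$ in any case.

\begin{lemma}[Estimating the correction]\label{lem:pilot}
There is a constant $L$, depending only on $G$, $K$, $K'$ and $\|\omega\|_\infty$, such that for $p\in\Pc_K$ and $\hat p\in\Pc_{K'}$,
\[
\|\hat\zeta_\gamma^{(k)}\|_\infty\le L^{k+1},\qquad\|\hat\zeta_\gamma^{(k)}-\zeta_\gamma^{(k)}\|_2\le L^{k+1}\|\hat p-p\|_2 .
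\]
\end{lemma}

With $k_n=\lceil\log\log n\rceil$ iterations, any polynomial rate for $\hat p$, however slow, therefore gives a consistent estimator of $\zeta_\gamma^*$.

\subsection{Rate multiple robustness}

We use cross-fitting \citep{chernozhukov} with a fixed number of folds of nearly equal size. Let $\hat U_i$ be \eqref{eq:U} evaluated at the $i$th observation, with all working functions fitted outside its fold. Put $\hat\psi=n^{-1}\sum_i\hat U_i$. The next two assumptions refer to each fold.

\begin{assumption}[Consistency]\label{as:cons}
The functions $\hat\pi_j$, $1/\hat\pi_j$ and $|\hat q_D|$ are bounded by a constant, and $\hat\zeta_\gamma\in\K_\gamma$. The errors $\|\hat\pi_j-\pi_{j0}\|_2$, $\|\hat m_j-m_j^\dagger\|_2$, $\|\hat q_D-q_D\|_2$ and $\|\hat\zeta_\gamma-\zeta^*_\gamma\|_2$ are all $o_p(1)$.
\end{assumption}

\begin{assumption}[Product rate]\label{as:rate}
At the fitted functions, the right side of \eqref{eq:Ubias} is $o_p(n^{-1/2})$.
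\end{assumption}

\begin{theorem}[Efficiency and rate multiple robustness]\label{thm:rate}
Under Assumptions~\ref{as:pos}--\ref{as:rate},
\[
\hat\psi-\psi=\Pn_n\eff+o_p(n^{-1/2}).
\]
Thus $\hat\psi$ is regular and efficient in $\N$. The sample variance of the $\hat U_i$ is consistent for the bound $E_p\eff^2$.
\end{theorem}

\begin{remark}
The targets $\pi_{j0}$ and $m_j^\dagger$ are defined under $p^{(j-1)}$. They can be fitted by applying $\V_1\circ\dots\circ\V_{j-1}$ to an ordinary loss function. As \citet{wang} point out in their setting, the fitting scheme determines whether an error in one nuisance function spreads to the others.
\end{remark}

\subsection{Efficiency under low smoothness}

We now replace the conditions on the fitted functions by a condition on $p$ alone.

\begin{assumption}[H\"older setting]\label{as:hol}
Each $X_v$ takes values in the product of a cube $[0,1]^{d_v}$, $d_v\ge0$, and a finite set, with $\mu_v$ uniform. The function $\omega$ belongs to the H\"older space $C^\alpha$.
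\end{assumption}

The H\"older norm is taken in the continuous coordinates and maximized over the discrete ones. Define
\[
\N(\alpha,K)=\{p\in\N\cap\Pc_K:\|p\|_{C^\alpha}\le K\},\qquad d^*=\max_{D\in\D(V)}\sum_{v\in\bar D}d_v .
\]

\begin{theorem}[Uniform efficiency]\label{thm:hol}
Under Assumption~\ref{as:hol}, if $\alpha>d^*/4$, there is an estimator $\tilde\psi$, depending on $\alpha$ and $K$, such that for every $\epsilon>0$,
\[
\sup_{p\in\N(\alpha,K)}\mathrm{Pr}_p\big\{n^{1/2}\,|\tilde\psi-\psi(p)-\Pn_n\eff|>\epsilon\big\}\to0 .
\]
\end{theorem}

The estimator is constructed in Appendix~\ref{app:hol}. It first selects the identification formula $\Psi(p)-\sum_\gamma\int\hat\zeta_\gamma p_\gamma\,d\mu$. It then writes this formula in terms of the marginal densities of the sets $\bar D$, and removes the plug-in bias by a Taylor expansion over independent subsamples. The total dimension of $X$ does not enter the condition.

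\section{Application}\label{sec:app}

The napkin graph has edges $W\to Z\to A\to Y$, $W\leftrightarrow A$ and $W\leftrightarrow Y$. Its districts are $\{Z\}$ and $\{W,A,Y\}$. The only route whose constraint does not hold automatically is $\gamma=(\{W,A,Y\},W,\{Y\})$. It requires that
\[
p_\gamma=\frac{I_W\{p(w)\,p(a,y\mid w,z)\}}{I_W\{p(w)\,p(a\mid w,z)\}}
\]
be free of $z$. The route fixes $Z$, integrates out $W$, and fixes $A$. For $\zeta=\zeta(z,a,y)$,
\[
\V_\gamma(\zeta)=\frac{\zeta_1-m_1(w,z)}{\pi_1(w,z)}+I_Zm_1,\qquad
\zeta_1=\frac{\zeta-m_3(z,a)}{\pi_3(z,a)}+I_Am_3 .
\]
Here $\pi_{10}=p(z\mid w)$ and $\pi_{30}=I_W\{p(w)p(a\mid w,z)\}$.

A counterfactual mean of $Y$ has $S=\{Y\}$ and $\omega=\omega(a,y)$. By Corollary~\ref{cor:eif}, its influence functions are $\V_\gamma^p\zeta-\psi$ with $I_Z\zeta=\omega$. Theorems~\ref{thm:rate} and~\ref{thm:hol} attain the bound whether $Z$ is discrete or continuous. This graph also shows that the constant in Theorem~\ref{thm:hol} is optimal.

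\begin{proposition}[Lower bound]\label{prop:low}
In the napkin graph, let $W\in[0,1]^d$ and $Z,A,Y\in\{-1,1\}$, so that $d^*=d$. Let $\psi$ be the mean of $Y$ under the intervention $A=1$, and let $K\ge2$. There is $c>0$ such that, for every $n$ and every estimator $\check\psi$,
\[
\sup_{p\in\N(\alpha,K)}\mathrm{Pr}_p\big\{|\check\psi-\psi(p)|\ge c\,n^{-4\alpha/(4\alpha+d)}\big\}\ge1/4 .
\]
In particular, no estimator is uniformly $n^{1/2}$-consistent when $\alpha<d^*/4$.
\end{proposition}

\section{Discussion}\label{sec:disc}

We have shown that composed doubly robust operators, applied to both the estimand and the constraints, give efficient and multiply robust estimators in every nested Markov model. Theorem~\ref{thm:tan} does not involve the estimand. It can be used for any pathwise differentiable parameter, and it provides the full set of mean zero functions for testing the model.

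The results have limitations. The densities must be bounded above and below relative to a product measure, which excludes correlated Gaussian laws. Efficiency refers to the nested Markov model, and inequality constraints are not used. The threshold $d^*/4$ is sharp over the class of all graphs, and for the napkin graph of Proposition~\ref{prop:low}. Particular graphs or effects may need less smoothness, and we do not treat $\alpha=d^*/4$. Finally, the number of routes can be very large. Using only some of them keeps Lemma~\ref{lem:U} valid, at a possible cost in efficiency. We have not studied finite sample performance.

\appendix
\begin{center}{\Large\bf Appendix}\end{center}

\section{Preliminaries}

\subsection{Routes}

Let $\I(R)$ be the set of endpoints of routes from $R$, with $\I(\varnothing)=\varnothing$. By definition, $\I(R)$ is the disjoint union of the sets $\I(D)$, $D\in\D(R)$. If $R$ is a single district, then $\I(R)=\{R\}\cup\bigcup_{h\in H(R)}\I(R\sm h)$. Concatenating routes shows that $\I(C)\subseteq\I(R)$ for $C\in\I(R)$.

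\begin{alemma}\label{lem:graph}
(i) If $h\in H(R)$, then $\I(R\sm h)\subseteq\I(R)$. (ii) If $C\in\I(R)$ and $C\subseteq R'\subseteq R$, then $C\in\I(R')$.
\end{alemma}

\begin{proof}
(i) Let $D$ be the district of $R$ that contains $h$. Then $h\in H(D)$. The districts of $R\sm h$ are those of $D\sm h$ together with the other districts of $R$, and the claim follows.

(ii) Take a route $(C_1,h_1,\dots,C_k)$ from $R$ to $C$. Let $D_i$ be the district of $R'\cap C_i$ that contains $C$. Then $D_1\in\D(R')$ and $D_k=C$, and $D_{i+1}$ is the district of $D_i\sm h_i$ that contains $C$. If $h_i\notin D_i$, then $D_{i+1}=D_i$. If $h_i\in D_i$, then $h_i\in H(D_i)$. Deleting repetitions gives a route from $R'$ to $C$.
\end{proof}

\subsection{Consistent families}

We will need the next two lemmas for first order perturbations as well as for densities, so we state them in a ring. Let $\mathbb A$ be a commutative ring with unit, equipped with commuting, additive, idempotent maps $I_v$ such that
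\[
I_v1=1,\qquad I_v(ab)=a\,I_vb\quad\text{whenever }I_va=a .
\]
Suppose that certain invertible elements, including $1$, are called \emph{positive}, and that these are closed under products, inverses and the maps $I_v$. We call $a$ a \emph{function of $x_R$} if $I_va=a$ for all $v\notin R$. Such elements form a subring, which is closed under every $I_u$ and under inverses of positive elements.

A kernel on $R$ is now a positive $r$ with $I_Rr=1$. The definitions of $r^D$ and $r_\gamma$, and the description of a route by fixings, carry over unchanged. The basic example is $\mathbb A=L^\infty$, where positive means bounded below by a positive constant.

Fix $R$. Call a set $A$ \emph{admissible} if $\D(A)\subseteq\I(R)$. If $A$ is admissible and $h\in H(A)$, then $A\sm h$ is admissible, by Lemma~\ref{lem:graph}(i). Given elements $(q_C)_{C\in\I(R)}$, put $q_A=\prod_{D\in\D(A)}q_D$ for admissible $A$, with $q_\varnothing=1$. The family is \emph{consistent on $R$} if each $q_C$ is a function of $x_{\bar C}$ and
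\begin{equation}\label{eq:cons}
I_hq_C=q_{C\sm h}\qquad\text{for all }C\in\I(R),\ h\in H(C).
\end{equation}

\begin{alemma}\label{lem:fam}
\begin{itemize}
\item[(i)] For a consistent family, $I_hq_A=q_{A\sm h}$ whenever $A$ is admissible and $h\in H(A)$. This uses \eqref{eq:cons} only for the district of $A$ that contains $h$.
\item[(ii)] For a positive consistent family on $R$, the element $q_R$ is a kernel on $R$, and $(q_R)_\gamma=q_{C_\gamma}$ for every route $\gamma$ from $R$.
\item[(iii)] Let $r$ be a kernel on $R$ such that $r_\gamma$ is a function of $x_{\bar C_\gamma}$ for every route $\gamma$ from $R$. Then $r=q_R$ for a positive consistent family on $R$.
\end{itemize}
\end{alemma}

\begin{proof}
(i) Let $D\in\D(A)$ contain $h$. Since $h$ has no child in $A$, it lies in no $\bar D'$ with $D'\in\D(A)$ and $D'\ne D$. So $I_hq_A=(I_hq_D)\prod_{D'\ne D}q_{D'}=q_{A\sm h}$.

(ii) Let $A$ be admissible. Removing its last vertex repeatedly and using (i) gives $I_Aq_A=1$ and
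\[
I_{A_{\succ v}}q_A=q_{A_{\preceq v}}=\prod_{D\in\D(A)}q_{D_{\preceq v}} .
\]
Hence, for $v\in D\in\D(A)$,
\begin{equation}\label{eq:ratio}
(q_A)_{(v)}=q_{D_{\preceq v}}/q_{D_{\prec v}} .
\end{equation}
The product over $v\in D$ telescopes to $(q_A)^D=q_D$. Alternating this identity with \eqref{eq:cons} along the route proves the claim.

(iii) We use induction on $|R|$. The case $R=\varnothing$ is trivial. Suppose that $R$ has several districts. Each $r^D$ satisfies the hypothesis on $D$, and $r=\prod_Dr^D$. The union of the families for the $r^D$ is then the required family.

Suppose that $R$ is a single district. The route $(R)$ shows that $r$ is a function of $x_{\bar R}$. For $h\in H(R)$, the kernel $I_hr$ satisfies the hypothesis on $R\sm h$. So $I_hr=q^h_{R\sm h}$ for a positive consistent family $q^h$ on $R\sm h$.

We show that these families agree where they overlap. Let $h\neq h'$ be in $H(R)$, and put $R'=R\sm\{h,h'\}$. By Lemma~\ref{lem:graph},
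\[
\I(R\sm h)\cap\I(R\sm h')=\I(R').
\]
The restrictions of $q^h$ and $q^{h'}$ to $\I(R')$ are consistent on $R'$. By (i), $q^h_{R'}=I_hI_{h'}r=q^{h'}_{R'}$. By (ii), the two restrictions coincide. The families $q^h$ thus merge into one, and adjoining $q_R=r$ gives a consistent family on $R$.
\end{proof}

Now take $R=V$. Let $\Theta_C$ be the set of functions $\theta$ of $x_{\bar C}$ with $I_h\theta=0$ for all $h\in H(C)$.

\begin{alemma}\label{lem:par}
The recursion over $|C|$ given by
\begin{equation}\label{eq:rec}
q_C=\theta_C-\sum_{\varnothing\ne B\subseteq H(C)}(-1)^{|B|}q_{C\sm B}
\end{equation}
is a bijection from $\prod_{C\in\I(V)}\Theta_C$ to the consistent families on $V$. In particular, $q_V=F(\theta)$ for a polynomial $F$ with integer coefficients that depends only on $G$.
\end{alemma}

\begin{proof}
Given a consistent family, let $\theta_C=\prod_{h\in H(C)}(1-I_h)q_C\in\Theta_C$. Expanding the product and using Lemma~\ref{lem:fam}(i) gives \eqref{eq:rec}. Clearly \eqref{eq:rec} determines $\theta$ from the family.

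Conversely, define the $q_C$ by \eqref{eq:rec}, and suppose that consistency holds for all sets smaller than $C$. Then $q_C$ is a function of $x_{\bar C}$. Let $h\in H(C)$ and $\varnothing\neq B\subseteq H(C)$. We claim that $I_hq_{C\sm B}=q_{C\sm(B\cup h)}$. If $h\notin B$, this is Lemma~\ref{lem:fam}(i). If $h\in B$, it holds because $h\notin\overline{C\sm B}$. Now apply $I_h$ to \eqref{eq:rec}. The terms for $B$ and $B\cup h$, with $B\ne\varnothing$ and $h\notin B$, cancel in pairs. The term for $B=\{h\}$ remains, so $I_hq_C=q_{C\sm h}$.
\end{proof}

\section{Proofs of multiple robustness}

\begin{proof}[Proof of Lemma~\ref{lem:score}]
For uniformly bounded families of functions, differentiability in $L^2$ is preserved by the maps $I_v$, by products, and by reciprocals of functions bounded away from zero. The usual rules apply, by dominated convergence. If $q_t$ has score $s$, then $I_{V\sm B}q_t$ has score $E_q(s\mid X_B)$. A fixing maps $q$ to $q\,I_{V\sm B}q/I_{V\sm(B\cup v)}q$, so the new score is $s+E_q(s\mid X_B)-E_q(s\mid X_v,X_B)$. Iterating proves the lemma.
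\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dr}]
Consider one step, drop the index $j$, and write $q=p^{(j-1)}$ and $q'=q/\pi_0$. For any function $m$ of $(x_v,x_B)$ we have $E_q(m/\pi_0\mid X_B)=I_vm$. Also $E_{q'}\zeta=E_q(m^\dagger/\pi_0)$. Therefore
\[
E_q\V(\zeta)-E_{q'}\zeta=E_q\Big\{\frac{m^\dagger-m}{\pi}+\frac{m}{\pi_0}-\frac{m^\dagger}{\pi_0}\Big\}=E_q\Big\{\Big(\frac1\pi-\frac1{\pi_0}\Big)(m^\dagger-m)\Big\}.
\]
Summing over the steps gives \eqref{eq:bias}. Since conditional expectations are self-adjoint,
\[
E_{q'}(\zeta\,\A s)=E_q\Big(\frac\zeta{\pi_0}\A s\Big)=E_q\Big\{s\Big(\frac{\zeta-m^\dagger}{\pi_0}+I_vm^\dagger\Big)\Big\}.
\]
Applying this for $j=J,\dots,1$ gives \eqref{eq:adj}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:U}]
Apply \eqref{eq:bias} to each operator in \eqref{eq:U}, and recall that $E_{p_\gamma}\zeta_\gamma=0$. By the Cauchy--Schwarz inequality, the resulting bias terms are bounded by a multiple of the first sum in \eqref{eq:Ubias}. With $\Delta_D=q_D-\tilde q_D$, the rest of $E_pU-\psi$ is
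\[
\int\omega\Big\{\prod_D\tilde q_D+\sum_D\Delta_D\prod_{D'\ne D}\tilde q_{D'}-\prod_D(\tilde q_D+\Delta_D)\Big\}d\mu .
\]
After the last product is expanded, every remaining term contains $\Delta_D\Delta_{D'}$ for some $D\ne D'$. This gives the second sum.
\end{proof}

\section{Tangent space theory}

\begin{proof}[Proof of Theorem~\ref{thm:tan}]
Give $\K_\gamma$ the inner product of $L^2(p_\gamma)$. Define the bounded operator
\[
\C_p:L^2_0(p)\to\bigoplus_{\gamma\in\Gamma}\K_\gamma,\qquad\C_ps=(Q_\gamma\A_\gamma s)_{\gamma\in\Gamma}.
\]
The norms of $L^2(p)$ and $L^2(p_\gamma)$ are equivalent to $\|\cdot\|_2$, uniformly over $p\in\Pc_K$.

\emph{Step 1: $\T\subseteq\ker\C_p$.} Along a path in $\N$, each $(p_t)_\gamma$ is a function of $x_{\bar C_\gamma}$. So is its derivative $p_\gamma\A_\gamma s$, and hence so is $\A_\gamma s$. Thus $\C_ps=0$, and the kernel is closed.

\emph{Step 2: a subspace of $\T$.} By Lemmas~\ref{lem:fam} and~\ref{lem:par} with $\mathbb A=L^\infty$, the density $p$ has a unique positive consistent family. Let $\theta$ be its parameter. Let $\Xi_C$ be the range in $L^2$ of the projection
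\[
M_C=I_{V\sm\bar C}\prod_{h\in H(C)}(1-I_h).
\]
For $\xi\in\prod_C\Xi_C$, put
\[
L_p\xi=p^{-1}\sum_C\partial_CF(\theta)\,\xi_C .
\]
Suppose that $\xi$ is bounded. The consistent family with parameter $\theta+t\xi$ is a polynomial in $t$ with bounded coefficients, so it is positive for small $|t|$. By Lemma~\ref{lem:fam}(ii), $F(\theta+t\xi)$ is then a path in $\N$, and its score is $L_p\xi$. Bounded elements are dense in $\Xi_C$, and $L_p$ is continuous. Hence the closure $\T_0(p)$ of the range of $L_p$ is contained in $\T$.

\emph{Step 3: a uniform lower bound.} We claim that there is $\lambda>0$ such that $\|\C_ps\|^2\ge\lambda E_ps^2$ whenever $p\in\N\cap\Pc_K$ and $s\in L_0^2(p)$ is orthogonal to $\T_0(p)$. Otherwise there are $p_n\in\N\cap\Pc_K$ and $s_n\in L_0^2(p_n)$ with
\begin{equation}\label{eq:contra}
E_{p_n}s_n^2=1,\qquad s_n\perp\T_0(p_n),\qquad\|\C_{p_n}s_n\|\to0 .
\end{equation}

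Let $\mathbb A$ consist of the expressions $a+\varepsilon b$ with $\varepsilon^2=0$. Here $a=(a_n)$ is a bounded sequence in $L^\infty$, and $b=[b_n]$ is a bounded sequence in $L^2$, taken modulo sequences that tend to zero in $L^2$. Products and the maps $I_v$ act termwise. Call $a+\varepsilon b$ positive if the $a_n$ have a common positive lower bound. Its inverse is then $a^{-1}-\varepsilon a^{-2}b$. If $I_va=a$ and $I_vb=b$, then $I_v(ab'+a'b)=aI_vb'+(I_va')b$. So $\mathbb A$ has the properties required in Appendix~A.

Consider $r=(p_n)(1+\varepsilon[s_n])$. It is a kernel on $V$, because $E_{p_n}s_n=0$. For any $q\in\Pc$ and $s\in L^2$,
\[
I_{V\sm B}\{q(1+\varepsilon s)\}=(I_{V\sm B}q)\{1+\varepsilon E_q(s\mid X_B)\}.
\]
Applying this at each fixing gives
\[
r_\gamma=\big((p_n)_\gamma\big)\,\big(1+\varepsilon[\A_\gamma s_n]\big),
\]
where $\A_\gamma$ is computed at $p_n$. Each $(p_n)_\gamma$ is a function of $x_{\bar C_\gamma}$. By \eqref{eq:contra}, $Q_\gamma\A_\gamma s_n\to0$, so the class $[\A_\gamma s_n]$ is also a function of $x_{\bar C_\gamma}$. Hence $r$ satisfies the hypothesis of Lemma~\ref{lem:fam}(iii).

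By that lemma and Lemma~\ref{lem:par}, $r=F(\theta+\varepsilon\xi)$ with $\theta_C+\varepsilon\xi_C\in\Theta_C$. Setting $\varepsilon=0$ shows that the $n$th term of $\theta$ is the parameter of $p_n$. Since $M_C\xi_C=\xi_C$, we may represent $\xi_C$ by a sequence $\xi_{C,n}\in\Xi_C$. Now
\[
F(\theta+\varepsilon\xi)=F(\theta)+\varepsilon\sum_C\partial_CF(\theta)\,\xi_C .
\]
Comparing coefficients of $\varepsilon$ gives $\|s_n-L_{p_n}\xi_n\|_2\to0$. This contradicts the first two conditions in \eqref{eq:contra} and proves the claim.

Let $s\in\ker\C_p$. By Steps 1 and 2, its component orthogonal to $\T_0(p)$ is also in $\ker\C_p$. By the claim, this component is zero. Hence $\T_0(p)=\T=\ker\C_p$, which proves (i) and (ii).

\emph{Step 4: the adjoint.} Since $p_\gamma$ is a function of $x_{\bar C_\gamma}$, the map $Q_\gamma$ is the orthogonal projection of $L^2(p_\gamma)$ onto $\K_\gamma$. By \eqref{eq:adj},
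\[
\C_p^*\zeta=\sum_\gamma\V_\gamma^p\zeta_\gamma .
\]
The range of $\C^*_p$ lies in $(\ker\C_p)^\perp=\T^\perp$. By (ii), the self-adjoint operator $\C_p^*\C_p$ is invertible on $\T^\perp$. The range is therefore all of $\T^\perp$, which is (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eif}]
By Lemma~\ref{lem:score}, the product rule and \eqref{eq:adj}, the derivative of $\Psi$ along any path in $\Pc$ is $E_p(\varphi_0s)$. By \eqref{eq:bias}, $E_p\varphi_0=0$. So the influence functions form the set $\varphi_0+\T^\perp$, and Theorem~\ref{thm:tan}(iii) gives the first claim.

The iteration reads $\varphi_{k+1}=(1-\Lambda^{-1}\C_p^*\C_p)\varphi_k$. This operator is the identity on $\T$, and its restriction to $\T^\perp$ has spectrum in $[0,1-\lambda/\Lambda]$. This gives the stated bound. The increments $\Lambda^{-1}\C_p\varphi_k=\Lambda^{-1}\C_p(\varphi_k-\eff)$ of $\zeta^{(k)}$ decay geometrically, so $\zeta^{(k)}$ converges. Passing to the limit in \eqref{eq:iter} gives the last claim.
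\end{proof}

\section{Estimation theory}

\subsection{Proofs of Lemma~\ref{lem:pilot} and Theorem~\ref{thm:rate}}

\begin{proof}[Proof of Lemma~\ref{lem:pilot}]
Each of $\A_\gamma$ and $\V_\gamma^p$ is a finite sum of compositions of maps $I_v$ and multiplications by functions $a(p)$. Each $a(p)$ is built from $p$ by the $I_v$, products and reciprocals. It is therefore uniformly bounded and satisfies $\|a(\hat p)-a(p)\|_2\lesssim\|\hat p-p\|_2$.

Let $O$ be one of these operators and $\hat O$ its version at $\hat p$. Both are bounded on $L^2$ and on $L^\infty$, and
\[
\|(\hat O-O)f\|_2\lesssim\|f\|_\infty\|\hat p-p\|_2 .
\]
In the same way, $\varphi_0$ and $\hat\varphi_0$ are bounded, and $\|\hat\varphi_0-\varphi_0\|_2\lesssim\|\hat p-p\|_2$. So for some constant $L_0$, the sup norms of the $k$th iterates in \eqref{eq:iter} are at most $L_0^{k+1}$. The errors $e_k=\sum_\gamma\|\hat\zeta_\gamma^{(k)}-\zeta_\gamma^{(k)}\|_2$ satisfy $e_0=0$ and
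\[
e_{k+1}\le L_0e_k+L_0^{k+2}\|\hat p-p\|_2 .
\]
The lemma follows with $L=2L_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
At the true nuisance functions and $\zeta=\zeta^*$, the function \eqref{eq:U} equals $\psi+\eff$. Fix a fold, and let $\hat U$ be the fitted function.

We first show that $\|\hat U-\psi-\eff\|_2=o_p(1)$. In each operator, the fitted input $\hat\zeta_J$ converges in $L^2$, in probability, to its true counterpart. Suppose that this holds for $\hat\zeta_j$. It then holds for the conditional expectation $m_j^\dagger$, and by Assumption~\ref{as:cons} for $\hat m_j$. Since $1/\hat\pi_j$ is bounded and converges to $1/\pi_{j0}$, dominated convergence shows that it holds for $\hat\zeta_{j-1}$. Downward induction on $j$ proves the assertion.

Condition on the data outside the fold. By Chebyshev's inequality, the centered average of $\hat U-\psi-\eff$ over the fold is $o_p(n^{-1/2})$. Its mean is $o_p(n^{-1/2})$ by Lemma~\ref{lem:U} and Assumption~\ref{as:rate}. Summing over the folds gives the expansion. The same $L^2$ convergence, Markov's inequality and the law of large numbers give consistency of the sample variance.

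Finally, the scores $L_p\xi$ with $\xi$ bounded form a linear space that is dense in $\T$. The expansion is therefore equivalent to efficiency \citep[Section 25.3]{vdv}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hol}}\label{app:hol}

All bounds and $o_p$ terms below are uniform over $p\in\N(\alpha,K)$. After lowering $\alpha$ slightly and enlarging $K$, we may assume that $\alpha$ is not an integer. Products, the maps $I_v$, and reciprocals of functions bounded away from zero preserve bounded subsets of $C^\alpha$.

We use the following standard facts \citep[Sections 4.3 and 5.1]{gine}. Let $\Pi_\delta$ be the orthogonal projection onto sufficiently regular boundary-corrected wavelets of dyadic resolution $\delta$ on $[0,1]^d$, acting on the continuous coordinates only. Then
\begin{equation}\label{eq:wav}
\|f-\Pi_\delta f\|_\infty\lesssim\delta^\alpha\|f\|_{C^\alpha},\qquad\|\Pi_\delta f\|_{C^\alpha}\lesssim\delta^{-\alpha}\|f\|_\infty .
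\end{equation}
The projection estimator $\hat f$ of a bounded density $f$, computed from $n'$ observations, has mean $\Pi_\delta f$. If $n'\delta^d\ge\log n'$, it satisfies
\[
E\|\hat f-\Pi_\delta f\|_\infty\lesssim\{\log n'/(n'\delta^d)\}^{1/2}.
\]

\emph{Step 1: reduction to margins.} For $v\in D\in\D(V)$, put $B(v)=\bar D_{\prec v}$. Let $\mathcal B$ be the convex set of tuples $r=(r_D)_{D\in\D(V)}$ in which $r_D$ is a function of $x_{\bar D}$ with values in $[1/(2K),2K]$. For $r\in\mathcal B$, define the density
\[
\rho(r)=\prod_{D\in\D(V)}\prod_{v\in D}\frac{I_{\bar D_{\succ v}}r_D}{I_{\bar D_{\succeq v}}r_D}\in\Pc .
\]
Let $r^p$ be the tuple of margins $I_{V\sm\bar D}\,p$. By \eqref{eq:ratio}, the conditional density of $X_v$ given all its predecessors depends only on $(x_v,x_{B(v)})$. Hence $\rho(r^p)=p$ for $p\in\N\cap\Pc_K$.

For the same reason, the orthogonal projections
\[
\mathcal R_vf=E_p(f\mid X_v,X_{B(v)})-E_p(f\mid X_{B(v)})
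\]
have mutually orthogonal ranges. Their sum $\mathcal R$ is thus an orthogonal projection in $L^2(p)$. Along a path in $\N$, the density is the product of these conditional densities, so its score satisfies $\mathcal Rs=s$. In particular, $\mathcal R\eff=\eff$.

\emph{Step 2: the estimator.} Choose $a>1/(4\alpha)$ with $ad^*<1$, and a dyadic $\delta\asymp n^{-a}$. Choose $0<\kappa<\min\{a\alpha,(1-ad^*)/2\}$, and an integer $M\ge2$ with $(M+1)\kappa>1/2$.

Set aside $M+2$ disjoint blocks of $n_1=\lfloor n/\log n\rfloor$ observations, numbered $-1,0,\dots,M$. Call the remaining observations block $*$. Let $\hat r_i$ be the tuple of projection estimators of the margins from block $i$, and let $\bar r=\Pi_\delta r^p$. By Markov's inequality, with probability tending to one,
\begin{equation}\label{eq:good}
\|\bar r-r^p\|_\infty\le n^{-\kappa},\qquad\|\hat r_i-\bar r\|_\infty\le n^{-\kappa}\quad(i=-1,\dots,M).
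\end{equation}

Truncate $\hat r_{-1}$ to $[1/(2K),2K]$, and let $\hat p$ be its image under $\rho$. Run $k_n=\lceil\log\log n\rceil$ steps of \eqref{eq:iter} at $\hat p$. With $\delta'=2^{-\lceil\sqrt{\log n}\rceil}$, put
\[
\hat\zeta_\gamma=Q_\gamma\Pi_{\delta'}\hat\zeta_\gamma^{(k_n)},\qquad
\Phi(r)=\Psi\{\rho(r)\}-\sum_\gamma\int\hat\zeta_\gamma\,\rho(r)_\gamma\,d\mu .
\]
Since $\hat\zeta_\gamma\in\K_\gamma$, we have $\Phi(r^p)=\psi(p)$. Let $\Phi^{(j)}$ denote the $j$th derivative of $\Phi$. The estimator is
\[
\tilde\psi=\Phi(\hat r_0)+\Phi^{(1)}(\hat r_0)[\hat r_*-\hat r_0]+\sum_{j=2}^M\frac1{j!}\Phi^{(j)}(\hat r_0)[\hat r_1-\hat r_0,\dots,\hat r_j-\hat r_0].
\]
If $\hat r_0\notin\mathcal B$, we set $\tilde\psi=0$.

\emph{Step 3: the correction.} By Lemma~\ref{lem:pilot} and \eqref{eq:wav}, there is a deterministic $N=n^{o(1)}$ that bounds $1+\|\omega\|_{C^\alpha}+\sum_\gamma\|\hat\zeta_\gamma\|_{C^\alpha}$. The operators in \eqref{eq:iter} at the true $p$ are bounded on $C^\alpha$. So $\|\zeta_\gamma^{(k)}\|_{C^\alpha}\le L^{k+1}$, after enlarging $L$. On the event \eqref{eq:good}, Lemma~\ref{lem:pilot} and \eqref{eq:wav} then give
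\[
\|\hat\zeta_\gamma-\zeta_\gamma^{(k_n)}\|_2\lesssim L^{k_n+1}\{n^{-\kappa}+(\delta')^\alpha\}\to0 .
\]
Put $\tilde\varphi=\varphi_0-\sum_\gamma\V_\gamma^p\hat\zeta_\gamma$. Since $\lambda$ in Corollary~\ref{cor:eif} does not depend on $p$,
\begin{equation}\label{eq:phit}
\|\tilde\varphi-\eff\|_2=o_p(1),\qquad\|\tilde\varphi\|_{C^\alpha}\lesssim N .
\end{equation}

\emph{Step 4: derivatives of $\Phi$.} The functional $\Phi$ is built from $r$ by finitely many integrations, products and reciprocals, and it is linear in $(\omega,\hat\zeta)$. It is therefore infinitely differentiable in the sup norm on $\mathcal B$. Its $j$th derivative is a finite sum of terms. In each term, every direction appears once and is subjected only to integrations and to multiplications. The maps $I_v$ are contractions on $L^1$ and $L^\infty$, so for $r\in\mathcal B$ and $1\le j\le M+1$,
\begin{equation}\label{eq:der}
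|\Phi^{(j)}(r)[g_1,\dots,g_j]|\lesssim N\|g_1\|_1\prod_{i\ge2}\|g_i\|_\infty .
\end{equation}
In particular, $\Phi^{(1)}(r)[g]=\sum_D\int f_D(r)g_D\,d\mu$ for bounded functions $f_D(r)$ of $x_{\bar D}$. By \eqref{eq:der} with $j=2$,
\[
\|f_D(r)-f_D(r')\|_\infty\lesssim N\|r-r'\|_\infty .
\]

We now compute $f_D(r^p)$. In the direction $g_D=r^p_Ds_D$, the density $\rho$ has score $s=\sum_D\sum_{v\in D}\mathcal R_vs_D$. By Lemma~\ref{lem:score} and \eqref{eq:adj}, the derivative of $\Phi$ is $E_p(\tilde\varphi s)$. Hence $f_D(r^p)=\sum_{v\in D}\mathcal R_v\tilde\varphi$. By \eqref{eq:phit} and Step 1,
\begin{equation}\label{eq:f}
\|f_D(r^p)\|_{C^\alpha}\lesssim N,\qquad\Big\|\sum_Df_D(r^p)-\eff\Big\|_2=\|\mathcal R(\tilde\varphi-\eff)\|_2=o_p(1).
\end{equation}

\emph{Step 5: approximation bias.} Since $\Pi_\delta$ is an orthogonal projection,
\[
\Phi^{(1)}(r^p)[\bar r-r^p]=-\sum_D\int\{(1-\Pi_\delta)f_D(r^p)\}\,\{(1-\Pi_\delta)r_D^p\}\,d\mu .
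\]
By \eqref{eq:wav} and \eqref{eq:f}, this is $O(N\delta^{2\alpha})$. By \eqref{eq:der}, so is the second order Taylor remainder. As $2a\alpha>1/2$,
\[
\Phi(\bar r)-\psi(p)=O(N\delta^{2\alpha})=o(n^{-1/2}).
\]

\emph{Step 6: stochastic terms.} Write $\hat r_i-\hat r_0=\Delta+e_i$, with $\Delta=\bar r-\hat r_0$ and $e_i=\hat r_i-\bar r$. Expand $\tilde\psi$ by multilinearity. There are three kinds of terms.

The terms that contain no $e_i$ form the Taylor polynomial of $\Phi$ at $\hat r_0$, evaluated at $\bar r$. On the event \eqref{eq:good}, their sum is
\[
\Phi(\bar r)+O(Nn^{-(M+1)\kappa})=\psi(p)+o(n^{-1/2}).
\]

Next take a term of order $j\ge2$ that contains some $e_i$. Condition on all blocks other than $i$, and suppose that they satisfy \eqref{eq:good}. By \eqref{eq:der}, the term equals $\sum_D\int u_De_{i,D}\,d\mu$ for fixed functions with $\|u_D\|_\infty\lesssim Nn^{-\kappa}$. This is the centered average of $\sum_D\Pi_\delta u_D$ over block $i$. Its conditional variance is $O(N^2n^{-2\kappa}/n_1)=o(1/n)$. There are boundedly many such terms, so their sum is $o_p(n^{-1/2})$.

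The last term, $\Phi^{(1)}(\hat r_0)[e_*]$, is the centered average over block $*$ of $\sum_D\Pi_\delta f_D(\hat r_0)$. This function does not depend on block $*$. By Step 4 and \eqref{eq:wav}, its $L^2$ distance from $\eff$ is
\[
O_p(Nn^{-\kappa}+N\delta^\alpha)+o_p(1)=o_p(1).
\]
So the term equals the average of $\eff$ over block $*$, up to $o_p(n^{-1/2})$. Block $*$ contains $n-o(n)$ observations, and $E_p\eff^2\le E_p\varphi_0^2$ is bounded. That average is therefore $\Pn_n\eff+o_p(n^{-1/2})$, which completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:low}}

Let $g$ be smooth, compactly supported in $(0,1)^d$ and odd about the center of the cube, with $\int g^2=1$. Let $1/\delta=\lceil n^{2/(4\alpha+d)}\rceil$. Divide $[0,1]^d$ into $k=\delta^{-d}$ cubes of side $\delta$, with lower corners $w_j$. For $\sigma\in\{-1,1\}^k$, put
\[
u_\sigma(w)=c_0\delta^\alpha\sum_j\sigma_j\,g\{(w-w_j)/\delta\},\qquad p_\sigma=1+z(1+y)u_\sigma(w).
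\]
For a small constant $c_0$, we have $|u_\sigma|\le1/4$, $p_\sigma\in\Pc_2$ and $\|p_\sigma\|_{C^\alpha}\le2$.

Under $p_\sigma$ we have $p(w)=1$, $p(a\mid w,z)=1$ and $p(y\mid w,z,a)=1+yzu_\sigma/(1+zu_\sigma)$. The distribution of $u_\sigma(W)$ is symmetric. For the route $\gamma$ of Section~\ref{sec:app}, it follows that
\[
(p_\sigma)_\gamma=1+y\int\frac{zu_\sigma}{1+zu_\sigma}\,dw=1-y\int\frac{u_\sigma^2}{1-u_\sigma^2}\,dw .
\]
This is free of $z$, so $p_\sigma\in\N(\alpha,K)$. Moreover,
\[
\psi(p_\sigma)=-\int\frac{u_\sigma^2}{1-u_\sigma^2}\,dw\le-c_0^2\delta^{2\alpha}.
\]
The density $p\equiv1$ also belongs to $\N(\alpha,K)$, and it has $\psi=0$.

Let $\chi^2$ be the chi-square divergence of the uniform mixture of the laws $p_\sigma^{\otimes n}$ from $\mu^{\otimes n}$. For independent uniform $\sigma$ and $\sigma'$,
\[
1+\chi^2=E\Big(1+\frac{2c_0^2\delta^{2\alpha}}k\sum_j\sigma_j\sigma_j'\Big)^n\le\exp(2c_0^4n^2\delta^{4\alpha+d})\le\exp(2c_0^4).
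\]
Here we used $1+x\le e^x$ and $\cosh x\le e^{x^2/2}$. For small $c_0$, the total variation distance between the mixture and $\mu^{\otimes n}$ is thus at most $1/2$. The two error probabilities of any test between them sum to at least $1/2$. Apply this to the test that rejects when $\check\psi\le-c_0^2\delta^{2\alpha}/2$. Under $p\equiv1$ or under some $p_\sigma$, the error of $\check\psi$ is then at least $c_0^2\delta^{2\alpha}/2$ with probability at least $1/4$. Since $\delta^{2\alpha}\asymp n^{-4\alpha/(4\alpha+d)}$, the proposition follows. \qed

\end{document}
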